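\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\k}{\Bbbk}
\newcommand{\kbar}{\overline{\Bbbk}}
\newcommand{\St}{\mathrm{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cobar}{\mathbf{\Omega}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}

\title[The double suspension of the based loop space]{The double suspension of the based loop space at large primes}
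\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $p$ is an odd prime and $X$ is an $r$-connected complex of dimension at most $r+2p-2$, with $r \geq 1$, then $\Sigma^2\Omega X$ is $p$-locally a wedge of Moore spaces.
It follows that the Steenrod reduced powers vanish on the loop space of any finite complex at all large primes, which settles a problem going back to McGibbon and Wilkerson.
Neither the number of suspensions nor, for $r \geq 2$, the bound on the dimension can be improved.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The reduced powers $\St^i$, $i>0$, vanish on the mod~$p$ cohomology of a finite complex $X$ as soon as $2p-2$ exceeds its dimension.
This observation says nothing about the based loop space $\Omega X$, whose cohomology is usually nonzero in infinitely many degrees.
Still, $\Omega X$ is governed by a finite amount of data.
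For simply connected $X$, its chains are modeled by a free algebra on generators of degree less than $\dim X$ \cite{AH56, Ada56}.
Medina-Mardones and Rivera \cite{MR21} showed that Adams' cobar construction carries an $E_\infty$-coalgebra structure, compatible with its product, which determines the Steenrod operations of $\Omega X$.
Does the bound on the generators force these operations to vanish at large primes?
The Cartan formula does not decide this, since the algebra $H_*(\Omega X)$ need not be finitely generated \cite{Lem74}.

The problem goes back to McGibbon and Wilkerson \cite{MW86}.
They proved that if $\pi_*(X) \otimes \mathbb{Q}$ is finite dimensional then, at almost all primes, $\Omega X$ is a product of spheres and loop spaces of spheres.
For a general finite complex the Bockstein has to be left aside, because $H_*(\Omega X;\Z)$ can have torsion at every prime \cite{Ani86, Avr86}.
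Anick \cite{Ani89} treated the top reduced power, showing that $p$th powers vanish in $\widetilde H^*(\Omega X;\Fp)$ for large $p$.
He later conjectured a product decomposition of $\Omega X$ at almost all primes \cite{Ani92}, which predicts that $\Sigma\Omega X$ is a wedge of spheres and Moore spaces.

Our main result is that this prediction holds for every finite complex after one more suspension.
We write $M(H,i)$ for the Moore space with homology $H$ in degree~$i$.

\begin{theorem*}
Let $p$ be an odd prime and let $X$ be an $r$-connected CW complex, $r \geq 1$, of dimension at most $r+2p-2$.
Then
\[
(\Sigma^2 \Omega X)_{(p)} \ \simeq\ \bigvee_{i \geq 1} M\big(H_i(\Omega X;\Z_{(p)}),\, i+2\big).
\]
\end{theorem*}

No finite type hypothesis is needed, so the theorem applies to universal covers.
This solves the problem above for any fundamental group, with a bound that depends only on the dimension.

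\begin{corollary*}
Let $X$ be a connected CW complex of dimension $n$.
For every odd prime $p \geq (n+1)/2$ and every $i>0$, the operation $\St^i$ vanishes on $H^*(\Omega X;\Fp)$.
\end{corollary*}

We prove the splitting more generally for homotopy fibers (Theorem~\ref{t:main}).
For $r \geq 2$ it fails in dimension $r+2p-1$.
Two suspensions are needed: for each odd prime there is a simply connected $5$-dimensional complex for which one is not enough.

Our approach has a parallel in the idea underlying \cite{MR21} and the earlier work of Baues \cite{Bau80, Bau98}.
The cobar construction is the complex of chains on a monoid generated by cubes, one of dimension $j-1$ for each $j$-simplex of $X$, and its higher structure should be read from this monoid.
In those papers the monoid is used to produce cooperations.
We work with local systems on $X$, which correspond to its actions.
An action of the monoid on any object, however large, is specified by cubes of endomorphisms of dimension less than $\dim X$.
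In such a small range there is little difference between endomorphisms of a chain complex and suitably filtered endomorphisms of a wedge of Moore spaces.
This leads to our second result.

\begin{theorem*}
Let $p$ and $X$ be as in the first theorem.
Every dg module over the $p$-local cobar construction of $X$ whose homology lies in finitely many degrees, all at least $3$, is quasi-isomorphic to the reduced chains on a wedge of Moore spaces with a homotopy coherent action of $\Omega X$.
\end{theorem*}

To deduce the splitting, we apply this to truncations of the augmentation ideal of the cobar construction, shifted by two.
Equivariant maps from $\Sigma^2 \Omega X$ to the resulting wedges are again specified by data indexed by the cells of $X$, and we construct enough of them to detect all of the homology.

\subsection*{Related work}

Anick's theorem on $p$th powers \cite{Ani89} holds for $r$-connected complexes of dimension at most $rp$.
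For $r=1$ our range is about twice as large.
For $r \geq 3$ his is larger, but in it the other reduced powers need not vanish (Example~\ref{e:dimension}).
Menichi \cite{Men01} proved the vanishing of $p$th powers for the fiber of a map from a connected complex of dimension at most $p-1$ to a simply connected finite complex of dimension at most $p$.
We obtain the vanishing of all reduced powers with these bounds replaced by $2p-2$ and $2p-1$.
Steenrod operations also act on the Eilenberg--Moore spectral sequence \cite{Rec70}, but this determines them only up to filtration.

Product decompositions at almost all primes, and hence splittings of $\Sigma\Omega X$, have been obtained for rationally elliptic complexes \cite{MW86}, for two-cones \cite{Ani92}, and for moment-angle complexes and many polyhedral products \cite{SV25}.
See \cite{SV26, Eld26} for recent work on loop spaces of polyhedral products.
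Splittings after two suspensions occur in the study of Anick's spaces \cite{GT10}.
We do not address Anick's conjecture itself.

That homotopy theory is algebraic below the first $p$-torsion in the stable stems is the basis of Dwyer's tame homotopy theory \cite{Dwy79}, which describes $\Omega X$ in a bounded range of degrees at each prime.
Combining this sparseness with a bound on homological dimension in order to reach all degrees is in the spirit of the algebraicity theorems of Bousfield and Franke \cite{Bou85, Fra96, PP21}.
In Section~\ref{s:unstable} we also use the classical device of separating summands by the eigenvalues of a self-map, as in \cite{Ada69}.

\section{Conventions and preliminaries}

\subsection{Spectra and Moore spaces}

Unless stated otherwise, $p$ is an odd prime, $\k = \Z_{(p)}$, and homology has coefficients in $\k$.
Spectra are $p$-local, and so is the functor $\Sigma^\infty$.
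We identify chain complexes of $\k$-modules with modules over the Eilenberg--Mac\,Lane spectrum, also denoted $\k$, so that $\k \wedge E$ is the complex of chains on a spectrum $E$.
A spectrum is \emph{$t$-connective} if its homotopy groups vanish in degrees less than $t$.

Let $\kbar$ be the cofiber of the unit of $\k$.
For every $E$ there is a cofiber sequence
\begin{equation}\label{eq:hurewicz}
E \to \k \wedge E \to \kbar \wedge E .
\end{equation}
The first $p$-torsion in the stable stems is in degree $2p-3$, so $\kbar$ is $(2p-2)$-connective.

Given a $\k$-module $H$, realize a free resolution of $H$ over $\Z$ by a map between wedges of circles, and let $M(H,1)$ be its cone.
For $i \geq 1$ we set
\[
M(H,i) = \Sigma^{i-1}M(H,1), \qquad S(H,i) = \Sigma^\infty M(H,i).
\]
Their cells lie in dimensions $i$ and $i+1$.
If $i \geq 2$ then $M(H,i)$ is simply connected and $p$-local.
If, in addition, $H$ is finitely generated, it is a wedge of local spheres and of spaces $S^i \cup_{p^s} e^{i+1}$.

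\subsection{The cobar construction}\label{ss:cobar}

Let $\cobar C$ denote Adams' cobar construction on the singular chains $C$ of a pointed connected space $X$.
By \cite{MR21}, it is the complex of chains on a monoid in cubical sets, generated by a $(j-1)$-cube for each $j$-simplex.
Moreover, Adams' map from $\cobar C$ to the cubical singular chains of $\Omega X$ is a quasi-isomorphism of monoidal $E_\infty$-coalgebras.
In particular, it identifies the Steenrod operations on the mod~$p$ cohomology of $\cobar C$ with those of $\Omega X$.

\subsection{Local systems}

We work in the language of local systems.
A \emph{local system} on a space $B$ is a functor from $B$, regarded as an $\infty$-groupoid, to the $\infty$-category of pointed spaces, of spectra, or of chain complexes \cite{Lur09}.
On a pointed connected space $X$, a local system is the same as an object with a homotopy coherent action of $\Omega X$.
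Local systems of chain complexes thus correspond to dg modules over $\cobar C$.

Smash products, cofibers, mapping objects, truncations, $\Sigma^\infty$ and $\Omega^\infty$ are formed fiberwise.
An object is identified with the constant local system it defines.
By \emph{the fiber} of a local system we mean its value at the base point.

Let $(B,B')$ be a CW pair.
A \emph{relative map} $\mathcal{A} \to \cN$ of local systems on $B$ is a map together with a null-homotopy of its restriction to $B'$.
We write $[\mathcal{A},\cN]_{B,B'}$ for the set of homotopy classes of relative maps.
For spectra, a cofiber sequence in the variable $\cN$ induces a long exact sequence of these groups.
For constant local systems of spectra we have $[A,N]_{X,*} = [X \wedge A, N]$.

\subsection{Narrow pairs}

Let $(X,Y)$ be a CW pair with $X$ simply connected.
We say that it has \emph{dimension at most $d$} if $H^j(X,Y;G)=0$ for all $j>d$ and all $\k$-modules $G$.
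We use the same terminology for bounded below spectra.

For $c \geq 1$, we call the pair \emph{narrow of level $c$} if it is $c$-connected and has dimension at most $c+2p-2$.
In this case $Y$ is connected, and we take the base point in $Y$.
We call $X$ narrow of level $r$ if $(X,*)$ is.
For example, an $r$-connected CW complex with no cells above dimension $r+2p-2$ is narrow of level $r$.

The bound on the dimension enters through the following lemma.

\begin{lemma}\label{l:vanishing}
Let $X$ be simply connected, $A$ a bounded below spectrum, and $\cN$ a local system of spectra on $X$ with fiber $N$.
Then $[A,\cN]_{X,Y}=0$ in each of the following cases.
\begin{enumerate}
\item $(X,Y)$ has dimension at most $d$, $A$ has dimension at most $e$, and $N$ is $(d+e+1)$-connective.
\item $(X,Y)$ is $c$-connected, $A$ is $e$-connective, and $\pi_j N = 0$ for $j>c+e$.
\end{enumerate}
\end{lemma}

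\begin{proof}
A relative map is a section of the local system of mapping spectra $\Hom(A,\cN)$, trivialized over $Y$.
The obstructions to a null-homotopy of it lie in the groups $H^s(X,Y;[\Sigma^s A,N])$ for $s \geq 0$.
In the first case, the coefficients vanish for $s \leq d$ and the cohomology vanishes for $s>d$.
In the second, the cohomology vanishes for $s \leq c$ and the coefficients vanish for $s>c$.
\end{proof}

\subsection{The Goodwillie tower}\label{ss:goodwillie}

We will use the following facts from \cite{Goo03, Joh95, AM99}.
A simply connected pointed space $W$ is naturally the homotopy limit of a tower
\[
\dotsb \to Q_3W \to Q_2W \to Q_1W = QW = \Omega^\infty\Sigma^\infty W,
\]
where we assume $W$ to be $p$-local.
The fiber of $Q_kW \to Q_{k-1}W$ is naturally equivalent to
\[
\Omega^\infty\big(\partial_k \wedge W^{\wedge k}\big)_{h\Sigma_k},
\]
where $\partial_k$ is a spectrum with a $\Sigma_k$-action whose underlying spectrum is a wedge of spheres of dimension $1-k$.
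If $W$ is $w$-connected, then the fiber of $W \to Q_{k-1}W$ is $kw$-connected.

\section{Modules over the cobar construction and Moore spectra}\label{s:stable}

In this section we realize modules over the cobar construction of a narrow space by local systems whose fibers are wedges of Moore spectra.
We then compare these local systems with homotopy fibers.

\subsection{Lifting along the Hurewicz map}

\begin{lemma}\label{l:lifting}
Let $X$ be simply connected.
Suppose that $(X,Y)$ has dimension at most $d$, that $A$ is a spectrum of dimension at most $e$, and that $\cE$ is a local system of spectra with $t$-connective fiber.
If $d+e \leq t+2p-3$, then
\[
[A,\cE]_{X,Y} \to [A,\k \wedge \cE]_{X,Y}
\]
is surjective.
In particular, if $A$ has dimension at most $t+2p-3$, then every class in $H^t(A;H)$ is induced by a map $A \to S(H,t)$.
\end{lemma}

\begin{proof}
The fiber of $\kbar \wedge \cE$ is $(t+2p-2)$-connective, so $[A,\kbar \wedge \cE]_{X,Y}=0$ by Lemma~\ref{l:vanishing}(1).
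The first claim follows from \eqref{eq:hurewicz}.
For the second, take $X$ to be a point and $Y$ empty.
\end{proof}

The next lemma gains one more dimension in a special case.
This is what makes our final bound sharp.

\begin{lemma}\label{l:bottom}
Let $X$ be narrow of level $r$, let $H$ and $H'$ be $\k$-modules, and let $A = S(H,i-1)$.
Every class in $H^{i+r}(X \wedge A;H')$ is induced by a map $X \wedge A \to S(H',i+r)$.
\end{lemma}

\begin{proof}
The spectrum $\Sigma^\infty X$ has dimension at most $(r+1)+2p-3$.
By Lemma~\ref{l:lifting} there is a map $\Sigma^\infty X \to S(H_{r+1}(X),r+1)$ inducing an isomorphism on $H_{r+1}$.
The source and target of the resulting map
\[
X \wedge A \to S(H_{r+1}(X),r+1) \wedge A
\]
are $(i+r)$-connective, and the map is an isomorphism on $H_{i+r}$.
It is therefore an isomorphism on $H^{i+r}(-;H')$.
Its target has dimension at most $i+r+2$.
Since $p$ is odd we have $2 \leq 2p-3$, so Lemma~\ref{l:lifting} applies to the target.
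\end{proof}

\subsection{Realization by spectra}

Let $\cM$ be a local system of chain complexes.
Suppose that the homology groups $H_i$ of its fiber vanish unless $2 \leq i \leq m$.
We write $\tau_{\geq i}\cM$ for its $i$-connective cover, and we build a lift of $\cM$ starting from the top degree.

\begin{theorem}\label{t:stable}
Let $X$ be narrow of level $r$ and let $\cM$ be as above.
There is a sequence of local systems of spectra $\dotsb \to \cE_3 \to \cE_2$ on $X$, with $\cE_j = 0$ for $j>m$, and there are relative maps
\[
\alpha_i \in [S(H_i,i-1),\,\cE_{i+r}]_{X,*}, \qquad 2 \leq i \leq m,
\]
with the following properties.
\begin{enumerate}
\item $\cE_{i+1} \to \cE_i$ is the cofiber of the composite $S(H_i,i-1) \xrightarrow{\alpha_i} \cE_{i+r} \to \cE_{i+1}$.
\item The sequence $\k \wedge \cE_\bullet$ is equivalent to the sequence $\tau_{\geq \bullet}\cM$.
\end{enumerate}
In particular, $\k \wedge \cE_2 \simeq \cM$, and the fiber of $\cE_i$ is $\bigvee_{j \geq i} S(H_j,j)$.
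\end{theorem}

\begin{proof}
The description of the fiber follows from (1), since each $\alpha_i$ is null over the base point.
We argue by descending induction.
Suppose that $\cE_j$ has been constructed for all $j>i$, and put $A = S(H_i,i-1)$.
This spectrum is $(i-1)$-connective and has dimension at most $i$.

\emph{Step 1: the algebraic attaching map.}
Since $X$ is simply connected, the $i$th homology of $\cM$ is a constant local system.
Hence $\tau_{\geq i}\cM$ is the cofiber of a $\k$-linear map $\k \wedge A \to \tau_{\geq i+1}\cM$, which corresponds to a map of local systems of spectra
\[
\kappa \colon A \to \tau_{\geq i+1}\cM .
\]
Over the base point $\kappa$ is null, because $A$ has dimension at most $i$.
We choose a null-homotopy and regard $\kappa$ as a relative map.
The cofiber of $\tau_{\geq i+r}\cM \to \tau_{\geq i+1}\cM$ has no homotopy above degree $i+r-1$.
By Lemma~\ref{l:vanishing}(2), with $c=r$ and $e=i-1$, the map $\kappa$ lifts to
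\[
\widetilde\kappa \in [A,\tau_{\geq i+r}\cM]_{X,*} = [A,\k \wedge \cE_{i+r}]_{X,*}.
\]

\emph{Step 2: lifting it to spectra.}
The obstruction to lifting $\widetilde\kappa$ to $\cE_{i+r}$ is its image
\[
o \in [A,\kbar \wedge \cE_{i+r}]_{X,*}.
\]
By induction, the cofiber of $\cE_{i+r+1} \to \cE_{i+r}$ is the constant local system $S' = S(H_{i+r},i+r)$.
The fiber of $\kbar \wedge \cE_{i+r+1}$ is $(i+r+2p-1)$-connective.
Lemma~\ref{l:vanishing}(1), with $d=r+2p-2$ and $e=i$, gives $[A,\kbar \wedge \cE_{i+r+1}]_{X,*}=0$.
Therefore the map
\[
[A,\kbar \wedge \cE_{i+r}]_{X,*} \to [A,\kbar \wedge S']_{X,*} = [X \wedge A,\,\kbar \wedge S']
\]
is injective.
It sends $o$ to the obstruction to lifting to $S'$ the image of $\widetilde\kappa$ in
\[
[X \wedge A,\,\k \wedge S'] = H^{i+r}(X \wedge A;H_{i+r}).
\]
That obstruction vanishes by Lemma~\ref{l:bottom}.
So $o=0$, and $\widetilde\kappa$ lifts to some $\alpha_i \in [A,\cE_{i+r}]_{X,*}$.

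\emph{Step 3: the next stage.}
Define $\cE_i$ by (1).
Applying $\k \wedge -$ to the composite in (1) gives the $\k$-linear map corresponding to $\kappa$.
Its cofiber is $\tau_{\geq i+1}\cM \to \tau_{\geq i}\cM$, which proves (2).
\end{proof}

\subsection{Comparison with homotopy fibers}\label{ss:fibers}

Let $(X,Y)$ be narrow of level $c$ and let $F$ be the homotopy fiber of $Y \to X$.
It is $(c-1)$-connected, and in particular connected.
The homotopy fibers over all points of $X$ form a local system of unpointed spaces $\cF$.
Let $\cU$ be the cofiber of the map $\cF_+ \to S^0$ collapsing $\cF$ to the non-base point.
The fiber $U$ of $\cU$ is the unreduced suspension of $F$.

Since $\cF$ is the left Kan extension of the point along $Y \to X$, maps $\cF_+ \to \cN$ are the same as sections of $\cN$ over $Y$.
Consequently, for any local system of pointed spaces $\cN$, there is a natural bijection
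\begin{equation}\label{eq:universal}
[\cU,\cN]_{X,\emptyset} \cong [S^0,\cN]_{X,Y}.
\end{equation}
The same holds for $\Sigma^\infty\cU$ and local systems of spectra.
When $Y$ is a point, the chains on $\cU$ form the suspension of the augmentation ideal of $\cobar C$.

Fix $m \geq 2$ and put
\[
\cM = \tau_{\leq m}(\k \wedge \Sigma^\infty\cU).
\]
Its homology is $H_i = \widetilde H_{i-1}(F)$ for $i \leq m$, and this vanishes for $i \leq c$.

\begin{lemma}\label{l:comparison}
Suppose that $X$ is also narrow, and let $\cE_2$ be associated to $\cM$ by Theorem~\ref{t:stable}.
There is a map of local systems $g \colon \Sigma^\infty\cU \to \cE_2$ that induces an isomorphism on the homology of the fibers in degrees at most $m$.
\end{lemma}

\begin{proof}
The Hurewicz map followed by the truncation is a map $\Sigma^\infty\cU \to \cM \simeq \k \wedge \cE_2$.
By \eqref{eq:universal} it is an element of $[S^0,\k \wedge \cE_2]_{X,Y}$.
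The fiber of $\cE_2$ is $(c+1)$-connective, and $(X,Y)$ has dimension at most $(c+1)+2p-3$.
By Lemma~\ref{l:lifting} this element lifts to a map $g$, and by construction $\k \wedge g$ is the truncation map.
\end{proof}

This already shows that $\Sigma^\infty F$ is a wedge of Moore spectra, which is enough for the applications to Steenrod operations.

\section{From spectra to spaces}\label{s:unstable}

In this section we desuspend the preceding constructions.
The obstructions come from Whitehead products, and the groups containing them are not zero.
We avoid them by requiring every construction to commute with a map of degree $q$.
This map acts on a $k$-fold Whitehead product by $q^k$, and so distinguishes it from the linear terms for $2 \leq k \leq p-1$.

\subsection{Weights}

Fix a positive integer $q$ that is a primitive root modulo $p$.
Let $L = K(\k,1)$ be the $p$-local circle, with the self-equivalence $\psi$ given by multiplication by $q$.
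We regard $L$ as a local system with monodromy $\psi$ on another circle $\T$.

For a pointed space $V$, the space $L \wedge V$ inherits the self-equivalence $\psi$ and is likewise a local system on $\T$.
If $V$ is connected, then $L \wedge V$ is the $p$-localization of $\Sigma V$.
If $\cN$ is a local system on $X$, we regard $L \wedge \cN$ as a local system on $X \times \T$.

We denote by $\Gamma W$ the homotopy fiber of $W \to QW$.

\begin{lemma}\label{l:weights}
Let $V$ be $(w-1)$-connected, with $w \geq 2$, and let $W = L \wedge V$.
Let $A$ be a pointed CW complex with no cells above dimension $e$.
If $l \geq 1$ and $l+e+1 \leq pw$, then $\psi_* - q$ is an automorphism of
\[
\pi_l \Map_*(L \wedge A,\,\Gamma W),
\]
where $\psi_*$ is induced by the self-equivalence of $W$.
\end{lemma}

\begin{proof}
Let $f(t) = \prod_{k=2}^{p-1}(t-q^k)$.
By the choice of $q$, the integer $f(q)$ is a unit of $\k$.
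Hence $t-q$ acts invertibly on every $\k[t]$-module annihilated by a power of $f$, and it suffices to show that $f(\psi_*)$ is nilpotent on the group in the statement.

The space $W$ is $w$-connected, and $\Sigma^\infty\psi$ is $q$ times the identity of $\Sigma^\infty W$.
Thus $\psi$ acts on $\pi_*(\partial_k \wedge W^{\wedge k})$ as multiplication by $q^k$.
For $k<p$ the order of $\Sigma_k$ is invertible, so the homotopy groups of the homotopy orbits are the coinvariants, and $\psi$ acts on these by $q^k$ as well.
By Section~\ref{ss:goodwillie}, $f(\psi_*)$ therefore annihilates the homotopy groups of the fiber $D$ of $Q_{p-1}W \to Q_1W$.

The fiber of $\Gamma W \to D$ is the fiber of $W \to Q_{p-1}W$, which is $pw$-connected.
So $\pi_j\Gamma W \to \pi_jD$ is injective for $j \leq pw$, and $f(\psi_*)$ annihilates $\pi_j\Gamma W$ in this range.

Finally, $\Gamma W$ is $p$-local, so the group in the statement is $[\Sigma^{l+1}A,\Gamma W]$.
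The skeleta of $A$ give it a finite $\psi_*$-invariant filtration, whose quotients are subquotients of products of groups $\pi_j\Gamma W$ with $j \leq l+e+1 \leq pw$.
Hence $f(\psi_*)$ is nilpotent on it.
\end{proof}

\subsection{Desuspension of relative maps}

\begin{lemma}\label{l:desuspension}
Let $X$ be simply connected and let $(X,Y)$ have dimension at most $d$, with the base point in $Y$.
Let $\cW$ be a local system of pointed spaces on $X \times \T$ whose restriction to $* \times \T$ is $L \wedge V$, where $V$ is $(w-1)$-connected and $w \geq 2$.
Let $A$ be a pointed CW complex with no cells above dimension $e$.
If
\[
e<w \qquad\text{and}\qquad d+e+1 \leq pw,
\]
then the stabilization map
\[
[L \wedge A,\,\cW]_{X \times \T,\,Y \times \T} \to [L \wedge \Sigma^\infty A,\,\Sigma^\infty\cW]_{X \times \T,\,Y \times \T}
\]
is surjective.
\end{lemma}

\begin{proof}
An element of the target is a section $\sigma$ of $\Map_*(L \wedge A,Q\cW)$, trivialized over $Y \times \T$.
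Take the fiberwise homotopy fiber over $\sigma$ of
\[
\Map_*(L \wedge A,\cW) \to \Map_*(L \wedge A,Q\cW).
\]
This is a fibration over $X \times \T$ with a section over $Y \times \T$, and we must extend that section.

Put $W = L \wedge V$.
Since $\sigma$ is trivialized over $* \times \T$, the restriction of the fibration to this circle has fiber
\[
R = \Map_*(L \wedge A,\Gamma W)
\]
and monodromy $h \mapsto \psi \circ h \circ \psi^{-1}$.
The space $\Gamma W$ is $2w$-connected and $e<w$, so $R$ is simply connected.
The obstructions to extending the section therefore lie in the groups
\[
H^{l+1}(X \times \T,\,Y \times \T;\,\pi_lR), \qquad l \geq 2,
\]
with local coefficients.
Precomposition with $\psi$ is multiplication by $q$ on $\pi_lR$.
Hence the generator of $\pi_1(X \times \T) = \pi_1(\T)$ acts on $\pi_lR$ by $q^{-1}\psi_*$.

We compute these groups using the projection to $X$.
The terms that contribute are
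\[
H^{l+1}\big(X,Y;H^0(\T;\pi_lR)\big) \qquad\text{and}\qquad H^{l}\big(X,Y;H^1(\T;\pi_lR)\big).
\]
If $l>d$, both vanish by the dimension hypothesis.
If $l \leq d$, then $q^{-1}\psi_*-1$ is bijective on $\pi_lR$ by Lemma~\ref{l:weights}.
Its kernel and cokernel are $H^0(\T;\pi_lR)$ and $H^1(\T;\pi_lR)$, so both terms vanish again.
\end{proof}

\subsection{Realization by spaces}

\begin{theorem}\label{t:unstable}
In the situation of Theorem~\ref{t:stable}, there is a sequence of local systems of pointed spaces $\dotsb \to \cW_3 \to \cW_2$ on $X \times \T$ with the following properties.
\begin{enumerate}
\item The restriction of $\cW_i$ to $* \times \T$ is $L \wedge V_i$, where $V_i = \bigvee_{j \geq i} M(H_j,j)$.
\item The sequence $\Sigma^\infty\cW_\bullet$ is equivalent to the sequence $L \wedge \cE_\bullet$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $\cW_j = *$ for $j>m$, and suppose that $\cW_j$ has been constructed for all $j>i$, where $i \geq 2$.
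Let $A = M(H_i,i-1)$.
Smashing $\alpha_i$ with $L$ gives an element
\[
L \wedge \alpha_i \in [L \wedge \Sigma^\infty A,\,\Sigma^\infty\cW_{i+r}]_{X \times \T,\,* \times \T}.
\]
We apply Lemma~\ref{l:desuspension} with $d=r+2p-2$, $e=i$ and $w=i+r$.
Clearly $e<w$.
The inequality $d+e+1 \leq pw$ reads $2p-1 \leq (p-1)(i+r)$, and it holds because $i+r \geq 3$.
So $L \wedge \alpha_i$ is the stabilization of a relative map $L \wedge A \to \cW_{i+r}$.

Let $\cW_i$ be the cofiber of the composite $L \wedge A \to \cW_{i+r} \to \cW_{i+1}$.
Property (2) follows from Theorem~\ref{t:stable}(1).
Over $* \times \T$ the composite is null as a map of local systems.
Its cofiber there is $L \wedge (V_{i+1} \vee \Sigma A) = L \wedge V_i$, which proves (1).
\end{proof}

Restricting $\cW_2$ to $X$ gives an action of $\Omega X$ on $\bigvee_j M(H_j,j+1)$ whose reduced chains form the module $\Sigma\cM$.
This proves the second theorem of the introduction.

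\subsection{The splitting}

\begin{theorem}\label{t:main}
Let $p$ be an odd prime.
Suppose that $X$ is narrow of level $r$ and that $(X,Y)$ is narrow of level $c$, and let $F$ be the homotopy fiber of $Y \to X$.
Then
\[
(\Sigma^2F)_{(p)} \ \simeq\ \bigvee_{i \geq 1} M\big(H_i(F),\,i+2\big).
\]
\end{theorem}

\begin{proof}
We use the notation of Section~\ref{ss:fibers} and put $Z = L \wedge U \simeq (\Sigma^2F)_{(p)}$.
Fix $m \geq 2$.
Let $g$ be given by Lemma~\ref{l:comparison} and $\cW_2$ by Theorem~\ref{t:unstable}.
The bijection \eqref{eq:universal} also holds for the pair $(X \times \T,Y \times \T)$.
Under it, the map $L \wedge g \colon L \wedge \Sigma^\infty\cU \to \Sigma^\infty\cW_2$ corresponds to an element of
\[
[L \wedge \Sigma^\infty S^0,\,\Sigma^\infty\cW_2]_{X \times \T,\,Y \times \T}.
\]
The space $V_2$ is $c$-connected, so we may apply Lemma~\ref{l:desuspension} with $A=S^0$, $d=c+2p-2$, $e=0$ and $w=c+1$.
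The inequality $d+e+1 \leq pw$ reads $p-1 \leq (p-1)c$, which holds.
Using \eqref{eq:universal} again, we find that $L \wedge g$ is the stabilization of a map $L \wedge \cU \to \cW_2$.

On fibers this is a map $Z \to L \wedge V_2$ inducing an isomorphism on homology in degrees at most $m+1$.
Projecting onto the last wedge summand gives a map
\[
g_m \colon Z \to M\big(H_{m-1}(F),\,m+1\big)
\]
inducing an isomorphism on $H_{m+1}$.

Since $Z$ is a suspension, we can form the sums
\[
g_2+\dots+g_m \colon Z \to Z_m = \bigvee_{2 \leq j \leq m} M\big(H_{j-1}(F),\,j+1\big).
\]
They are compatible up to homotopy with the projections $Z_{m+1} \to Z_m$.
The connectivity of these projections tends to infinity, so the homotopy limit of the $Z_m$ is the infinite wedge.
We obtain a map from $Z$ to the infinite wedge whose effect on $H_{j+1}$ is that of $g_j$.
It is a homology isomorphism between simply connected $p$-local spaces, hence an equivalence.
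\end{proof}

Taking $Y$ to be a point and $c=r$ gives the first theorem of the introduction.

\section{Steenrod operations}

In this section we deduce the vanishing of the reduced powers, and we show by examples that the hypotheses of the splitting cannot be relaxed.

\subsection{Vanishing of the reduced powers}

\begin{corollary}\label{c:steenrod}
Let $p$ be an odd prime and let $F$ be one of the following spaces.
\begin{enumerate}
\item The loop space of an $r$-connected CW complex of dimension at most $r+2p-2$, where $r \geq 1$.
\item The loop space of a connected CW complex of dimension at most $2p-1$.
\item The homotopy fiber of a map from a connected CW complex of dimension at most $2p-2$ to a simply connected CW complex of dimension at most $2p-1$.
\end{enumerate}
Then $\St^i$ vanishes on $H^*(F;\Fp)$ for all $i>0$.
Moreover, the Atiyah--Hirzebruch spectral sequence for $E_*(F)$ collapses at the second page for every $p$-local spectrum $E$.
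\end{corollary}

\begin{proof}
Theorem~\ref{t:main} applies to each component of $F$.
In case (2), every component is equivalent to the loop space of the universal cover, which is narrow of level $1$.
In case (3), the mapping cylinder gives a pair that is narrow of level $1$.
Thus $\Sigma^\infty F_+$ is a wedge of Moore spectra and copies of $S^0$.
With any coefficients, the homology and cohomology of a Moore spectrum lie in two adjacent degrees, and both claims follow.
\end{proof}

By Section~\ref{ss:cobar}, in cases (1) and (2) the reduced powers defined by the $E_\infty$-structure of \cite{MR21} on the cobar construction vanish as well.

\subsection{The bounds on the dimension and on the prime}

\begin{example}\label{e:dimension}
Let $r \geq 2$ and let $X = S^{r+1} \cup_\alpha e^{r+2p-1}$, where $\alpha$ is an element of order $p$ detected by $\St^1$.
The Adams--Hilton model of $X$ \cite{AH56} has two generators.
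The boundary of the second represents the Hurewicz image of the adjoint of $\alpha$.
This is zero because $H_*(\Omega S^{r+1};\Z)$ is torsion-free, so the model has zero differential.
It follows that the homology suspension of $X$ is surjective and the cohomology suspension is injective.
The latter commutes with $\St^1$, so $\St^1$ is nonzero on $H^r(\Omega X;\Fp)$.
\end{example}

The bound $r+2p-2$ is therefore sharp for all $r \geq 2$.
For $r=1$, the splitting holds up to dimension $2p-1$ and fails in dimension $2p+1$, by the example with $r=2$.
We leave dimension $2p$ undecided.

The theorem is false for $p=2$.
The Moore space $X = \Sigma M(\Z/2,r)$ has dimension $r+2$.
By the James splitting, $M(\Z/2,r)^{\wedge 2}$ is a stable summand of $\Omega X$, and $\mathrm{Sq}^2$ is nonzero on it.

\subsection{The number of suspensions}

\begin{example}\label{e:single}
Let $p$ be odd and let $X$ be the $5$-skeleton of a CW model of $K(\Z/p,2)$ with finite skeleta.
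Theorem~\ref{t:main} applies to $\Omega X$, since $5 \leq 2p-1$.
We claim that $\Sigma\Omega X$ is not $p$-locally a wedge of spheres and Moore spaces.

We use coefficients in $\Fp$ and write $\beta$ for the Bockstein.
The loop map $\Omega X \to K(\Z/p,1)$ is $4$-connected, so it is an isomorphism on homology in degrees at most $3$.
Hence there are classes $u \in H_1(\Omega X)$ and $v \in H_2(\Omega X)$, mapping to generators, with
\[
\beta v = u, \qquad u^2=0, \qquad uv=vu.
\]
Let $a \in H^1(\Omega X)$ be the suspension of the fundamental class $x \in H^2(X)$, and let $b=\beta a$.
We have $\beta(v^{p-1}u) = (p-1)v^{p-2}u^2 = 0$.
The homology of $K(\Z/p,1)$ is the tensor product of an exterior algebra on $u$ and a divided power algebra on $v$, so $ab^{p-1}$ evaluates nontrivially on $v^{p-1}u$.
Therefore $ab^{p-1}$ is not in the image of $\beta$.

Now localize at $p$ and suppose that $\Sigma\Omega X$ is a wedge of spheres and Moore spaces.
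Its bottom summand is $M = M(\Z/p,2)$.
The pullback of $x$ along the evaluation map $\Sigma\Omega X \to X$ comes from a class on $M$ via the projection $\Sigma\Omega X \to M$.
Looping the evaluation map gives a left inverse of $\Omega X \to \Omega\Sigma\Omega X$.
So $a$ is the pullback of a class $a' \in H^1(\Omega M)$ along the composite
\[
\Omega X \to \Omega\Sigma\Omega X \to \Omega M .
\]
Put $b'=\beta a'$.
By Corollary~\ref{c:steenrod} applied to $M$,
\[
\beta\big(a'(b')^{p-1}\big) = (b')^p = \St^1b' = 0 .
\]
By the Bott--Samelson theorem, $H_*(\Omega M)$ is the tensor algebra on two generators connected by $\beta$.
Thus $\widetilde H^*(\Omega M)$ is acyclic for $\beta$, and $a'(b')^{p-1}$ lies in the image of $\beta$.
Pulling back to $\Omega X$ gives a contradiction.
\end{example}

The complex in this example varies with $p$.
It shows that no bound on $p$ in terms of the dimension alone can produce a splitting after a single suspension, so the two suspensions in the theorem announced in the introduction are necessary.

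\end{document}
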